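\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{mathpazo}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\bB{\mathbf{B}}
\def\bF{\mathbf{F}}
\def\bN{\mathbf{N}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\1{\mathbf{1}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title{\bfseries Universal central and local limit theorems for component counts with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The edges of an arbitrary finite graph are retained independently with arbitrary probabilities. It is shown that the number of connected components is asymptotically Gaussian if and only if its variance $\sigma^2$ diverges. The Wasserstein distance to the normal law is at most an absolute constant times $\sigma^{-1}\log\log(\sigma+16)$, which is optimal up to the iterated logarithm, and a local limit theorem holds with error $O(\sigma^{-2+\eps})$. Nothing is assumed about the geometry of the graph, its degrees or the distance to a phase transition. The proof combines discrete Malliavin calculus with an adaptive exposure of the edges. As a first application, inhomogeneous random graphs and critical percolation in every dimension are treated. A second application is a quantitative multivariate central limit theorem for Betti numbers of random cubical complexes, valid at every density.
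\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph, with loops and parallel edges allowed. Let $X=(X_e)_{e\in E}$ be independent random signs with $P(X_e=1)=p_e$ and $P(X_e=-1)=q_e=1-p_e$, where the numbers $p_e\in(0,1)$ are arbitrary. An edge $e$ is called open if $X_e=1$, and $K$ denotes the number of connected components of the graph formed by $V$ and the open edges. This covers bond percolation on any finite graph and every random graph with independent edges. The random variable $K$ is a Rademacher functional, that is, a function of $X$, and it is the simplest example of a Betti number. Discrete second-order Poincar\'e inequalities, such as the multivariate one of Krokowski and Th\"ale \cite{KT}, work well when the second-order discrete derivatives can be estimated by local counting, as for subgraph counts and intrinsic volumes. The second-order derivative of $K$ links edges that are arbitrarily far apart. Its size is governed by the critical behaviour of the model, which is unknown for most graphs. We show that this knowledge is not needed.

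\smallskip

Our results are the following. We write $\sigma^2=\Var(K)$, and $N$ is a standard Gaussian random variable.
\begin{itemize}
\item[(i)] There is an absolute constant $C$ such that, for every graph and all edge probabilities with $\sigma>0$,
$$
d_W\Big(\frac{K-\EE[K]}{\sigma},N\Big)\leq C\,\frac{\log\log(\sigma+16)}{\sigma}\,,
$$
where $d_W$ is the Wasserstein distance (Theorem \ref{thm:CLT}). Hence $K$ is asymptotically normal along a sequence of models if and only if $\sigma\to\infty$. An integer-valued random variable cannot have a rate better than $1/\sigma$.

\item[(ii)] In the same generality, the point probabilities of $K$ agree with the Gaussian density up to $O(\sigma^{-2+\eps})$, and the Kolmogorov distance is $O(\sigma^{-1+\eps})$ (Theorem \ref{thm:LLT}). The constants depend only on $\eps>0$.

\item[(iii)] For percolation on graphs of bounded degree with $n$ vertices we obtain the rate $n^{-1/2}\log\log n$ at every $p$, including the critical point of $\ZZ^d$ for all $d$. For the voxel model of a random cubical complex on a torus of side length $n$, the intrinsic volumes were shown in \cite{KT} to be jointly Gaussian with rate $n^{-d/2}$. We add the Betti numbers $\beta_0$ and $\beta_{d-1}$ to this vector, and also $\beta_1$ if $d=3$, at the price of a factor $\log\log n$ and uniformly in $p$ (Theorem \ref{thm:Betti}).
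\end{itemize}

\smallskip

Central limit theorems for $K$ have so far been obtained model by model. For $\ZZ^d$ we refer to Cox and Grimmett \cite{CG}, and to Zhang \cite{Zhang} and Penrose \cite{Penrose}, whose martingale arguments include the critical point but give no rate. Penrose and Peres \cite{PP} proved a local limit theorem on $\ZZ^d$, and de Ara\'ujo, Machado and Coletti \cite{AMC} recently obtained central limit theorems on some classes of graphs beyond the lattice. The Erd\H{o}s-R\'enyi graph was treated by Pittel \cite{Pittel} and Puhalskii \cite{Puhalskii}, and Betti numbers of random cubical sets by Hiraoka and Tsunoda \cite{HT}. For related functionals, two-arm estimates have been used to derive rates of convergence that are polynomially or more slowly decaying, but not optimal \cite{CS,LPY}. To our knowledge, no theorem for arbitrary graphs was available, and no rate of order $n^{-1/2+o(1)}$ was known at criticality in general dimension. The closest analogue of (i) and (ii) that we know is the normal law for the size of a uniformly random matching of an arbitrary graph \cite{Godsil,Kahn}. It rests on the real-rootedness of the matching polynomial, a property that the generating polynomial of $K$ does not have.

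We use the discrete Malliavin-Stein method of \cite{NPR,KRT,KT} together with four classical ideas. These are Newman's covariance comparison for monotone functions \cite{Newman}, the cluster fluctuation of Aizenman, Kesten and Newman \cite{AKN} (see also Hutchcroft \cite{Hutchcroft}), Karger's analysis of random edge contraction \cite{Karger}, and the extraction of a Bernoulli part \cite{DM,PP}. The step that makes the bounds depend on $\sigma$ alone is to reveal the edges in increasing order of their conditional influence, and to prove that small influences carry only a small share of the variance.

\smallskip

Section \ref{sec:prelim} collects the tools. Section \ref{sec:stein} contains two Malliavin-Stein bounds, and the central and the local limit theorem are proved in Sections \ref{sec:CLT} and \ref{sec:LLT}. Section \ref{sec:appl} is devoted to the applications. Throughout, $c$ and $C$ are positive constants that may change from line to line and are absolute unless stated otherwise. We put
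$$
\Lambda(x):=\log\log(x+16)\,,\qquad x\geq0\,.
$$
This function is increasing and concave, and $\Lambda\geq1$.

\section{Discrete Malliavin calculus}\label{sec:prelim}

All index sets below are finite, so no integrability questions arise. Proofs of the facts in the first two paragraphs can be found in \cite{KRT,KT} and the references given there.

\paragraph{Discrete derivatives.}
Let $X=(X_k)$ be independent signs with success probabilities $p_k$, and put $\omega_k:=\1\{X_k=1\}$. For $F=F(X)$ let $\bar F:=F-\EE[F]$, and let $F_k^\pm$ be the value of $F$ when $X_k$ is set to $\pm1$. We use the difference
$$
\Delta_kF:=F_k^+-F_k^-\,,
$$
which does not depend on $X_k$. The discrete Malliavin derivative is $D_kF=\sqrt{p_kq_k}\,\Delta_kF$. We call $F$ decreasing if $\Delta_kF\leq0$ for all $k$, and supermodular if $\Delta_k\Delta_\ell F\geq0$ for all $k,\ell$.

\paragraph{Covariance formula.}
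Let $X^t$ arise from $X$ by resampling each coordinate independently with probability $1-e^{-t}$. Put $P_tF:=\EE[F(X^t)\,|\,X]$ and $R:=\int_0^\infty e^{-t}P_t\,dt$. Integration by parts and Mehler's formula give
\begin{equation}\label{eq:cov}
\cov(F,F')=\sum_kp_kq_k\,\EE[(R\Delta_kF)(\Delta_kF')]\,.
\end{equation}
The operator $R$ preserves expectations, non-negativity and monotonicity, and it is a contraction in every $L^r$. In particular, $\Var(F)\leq\sum_kp_kq_k\EE[(\Delta_kF)^2]$. Since $\Delta_\ell P_t=e^{-t}P_t\Delta_\ell$, we also have $\EE|\Delta_\ell RF|\leq\frac12\EE|\Delta_\ell F|$.

\paragraph{Three inequalities.}
By Harris' inequality, two decreasing functionals have non-negative covariance. Next, let $\Phi$ be a bounded function of independent Poisson variables with means $w_k$, and let $\Phi^k$ be its value after the $k$th variable is increased by one. Then
\begin{equation}\label{eq:Poisson}
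\sum_kw_k\,(\EE[\Phi^k-\Phi])^2\leq\Var(\Phi)\leq\sum_kw_k\,\EE[(\Phi^k-\Phi)^2]\,.
\end{equation}
The lower bound is Bessel's inequality and the upper bound is the Poincar\'e inequality, see \cite[Chapter 18]{LP}. Finally, let $H$ be the terminal value of a martingale that starts at $0$ and has increments bounded by $1$, and let $\langle H\rangle$ be the sum of the conditional variances of its increments. Freedman's inequality \cite{Freedman} states that
\begin{equation}\label{eq:Freedman}
P(|H|\geq y,\ \langle H\rangle\leq m)\leq2\exp\Big(-\frac{y^2}{2m+2y/3}\Big)\,,\qquad y,m>0\,.
\end{equation}

\paragraph{Probability metrics.}
The distances $d_W$ and $d_K$ are the suprema of $|\EE[g(Y)]-\EE[g(Z)]|$ over $1$-Lipschitz functions $g$ and over indicators of half-lines, respectively. For random vectors, $d_3$ is the supremum over all $g\in C^3$ whose partial derivatives of orders one to three are bounded by $1$. It dominates the distance $d_4$ of \cite{KT}.

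\paragraph{Component counts.}
The components of the open graph are called clusters. The same definitions apply to a hypergraph, where an open hyperedge connects all its vertices. The number
$$
h_e:=-\Delta_eK
$$
is one less than the number of clusters met by $e$ when $e$ is closed. It is non-negative and decreasing, so $K$ is decreasing and supermodular. For a graph, $h_e\in\{0,1\}$, and we call $\EE[h_e]$ the influence of $e$. For distinct edges $e,f$ of a graph,
\begin{equation}\label{eq:parallel}
(1-\omega_e)(1-\omega_f)\,\Delta_e\Delta_fK=\1\{e\text{ and }f\text{ join the same two distinct clusters}\}\,.
\end{equation}
Sums over $A$ run over all clusters, and sums over $\{A,B\}$ over all unordered pairs of distinct clusters. We write $E(A,B)$ for the set of edges joining $A$ and $B$, and
$$
W:=\sum_{e\in E}p_e\,.
$$

\section{Central and local limit theorems}

\subsection{Two discrete Malliavin-Stein bounds}\label{sec:stein}

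For decreasing supermodular functionals, the normal approximation is controlled by the third cumulant alone.

\begin{theorem}\label{thm:third}
Let $F$ be supermodular with $-1\leq\Delta_kF\leq0$ for all $k$. Put $\sigma^2:=\Var(F)$ and $\kappa_3:=\EE[\bar F^3]$, and assume that $\sigma>0$. Then
$$
d_W(\bar F/\sigma,N)\leq\frac{\kappa_3+2\sigma^2}{\sigma^3}\qquad\text{and}\qquad\EE|\bar F|^3\leq2\sigma^3+2\sigma^2+\kappa_3\,.
$$
\end{theorem}
\begin{proof}
Put $h_k:=-\Delta_kF$ and $\Gamma:=\sum_kp_kq_k\,h_k\,Rh_k$. Both $h_k$ and $Rh_k$ are non-negative and decreasing, so $\Gamma$ is decreasing, and $\EE[\Gamma]=\sigma^2$ by \eqref{eq:cov}. Let $f$ be a function whose derivative is $L$-Lipschitz. Since $F$ equals $F_k^+$ or $F_k^-$, Taylor's formula gives $|\Delta_kf(\bar F)+f'(\bar F)h_k|\leq Lh_k^2/2\leq Lh_k/2$. By \eqref{eq:cov},
\begin{equation}\label{eq:ibp}
\big|\EE[\bar Ff(\bar F)]-\EE[\Gamma f'(\bar F)]\big|\leq L\sigma^2/2\,.
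\end{equation}
The choice $f(x)=x^2/2$ shows that $\cov(\Gamma,F)\leq(\kappa_3+\sigma^2)/2$. For general $f$, the functionals $LF\pm f'(\bar F)$ are decreasing, so Harris' inequality yields $|\cov(\Gamma,f'(\bar F))|\leq L\cov(\Gamma,F)$. Together with \eqref{eq:ibp} this gives
$$
\big|\EE[\bar Ff(\bar F)]-\sigma^2\EE[f'(\bar F)]\big|\leq L\,(\sigma^2+\kappa_3/2)\,.
$$
The solution of the Stein equation for a $1$-Lipschitz test function has a $2$-Lipschitz derivative \cite[Lemma 2.4]{CGS}. After rescaling by $\sigma$, this proves the first claim. The second one follows with $f(x)=x|x|$.
\end{proof}

The next bound is a multivariate second-order Poincar\'e inequality. It differs from the one in \cite{KT} in that only first moments of the second-order derivatives appear. These enter through the seminorm
$$
\Theta(F):=\sum_kp_kq_k\,\EE|\Delta_kF|+\sum_{k\neq\ell}p_kq_kp_\ell q_\ell\,\EE|\Delta_k\Delta_\ell F|\,.
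$$

\begin{theorem}\label{thm:multi}
Let $\bF=(F_1,\ldots,F_m)$ be a vector of centred Rademacher functionals with $|\Delta_kF_i|\leq b$ for all $i$ and $k$. Let $\bN$ be a centred Gaussian vector with the same covariance matrix $\Sigma$. Then
$$
d_3(\bF,\bN)\leq m^2b^2\sum_{i=1}^m\Theta(F_i)\,.
$$
\end{theorem}
\begin{proof}
Write $\Theta_1(F)$ and $\Theta_2(F)$ for the two sums in $\Theta(F)$. Put $\Gamma_{ij}:=\sum_kp_kq_k(R\Delta_kF_i)(\Delta_kF_j)$, so that $\EE[\Gamma_{ij}]=\Sigma_{ij}$. Let $f$ have second partial derivatives bounded by $1$. By \eqref{eq:cov} and Taylor's formula,
$$
\Big|\EE[F_if(\bF)]-\sum_j\EE[\Gamma_{ij}\,\partial_jf(\bF)]\Big|\leq\tfrac12m^2b^2\,\Theta_1(F_i)\,.
$$
We have $|\Delta_\ell\partial_jf(\bF)|\leq mb$ and $|\Delta_\ell\Gamma_{ij}|\leq b\sum_{k\neq\ell}p_kq_k(|\Delta_\ell R\Delta_kF_i|+|\Delta_\ell\Delta_kF_j|)$. A second application of \eqref{eq:cov} thus gives
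$$
|\cov(\partial_jf(\bF),\Gamma_{ij})|\leq mb\sum_\ell p_\ell q_\ell\,\EE|\Delta_\ell\Gamma_{ij}|\leq mb^2\big(\tfrac12\Theta_2(F_i)+\Theta_2(F_j)\big)\,.
$$
Now let $g$ be a test function for $d_3$, take $\bN$ independent of $\bF$, and put $f_{i,t}(x):=\EE[\partial_ig(\sqrt{1-t}\,x+\sqrt t\,\bN)]$. Gaussian integration by parts shows that
$$
\frac{d}{dt}\EE[g(\sqrt{1-t}\,\bF+\sqrt t\,\bN)]=\frac1{2\sqrt{1-t}}\sum_i\Big(\sum_j\Sigma_{ij}\EE[\partial_jf_{i,t}(\bF)]-\EE[F_if_{i,t}(\bF)]\Big)\,.
$$
The second partial derivatives of $f_{i,t}$ are bounded by $1-t$. Hence the right-hand side is at most $\frac34m^2b^2\sum_i\Theta(F_i)$ in absolute value, and it remains to integrate over $t\in(0,1)$.
\end{proof}

\subsection{A universal central limit theorem}\label{sec:CLT}

From now on $\sigma^2:=\Var(K)$ and $\kappa_3:=\EE[\bar K^3]$.

\begin{theorem}\label{thm:CLT}
There is an absolute constant $C$ such that, for every finite graph and all edge probabilities with $\sigma>0$,
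$$
\kappa_3\leq C\sigma^2\Lambda(\sigma)\qquad\text{and}\qquad d_W(\bar K/\sigma,N)\leq C\,\frac{\Lambda(\sigma)}{\sigma}\,.
$$
In particular, along any sequence of such models, $\bar K/\sigma$ converges in distribution to $N$ if and only if $\sigma\to\infty$.
\end{theorem}

\begin{remark}\rm
The variable $\bar K/\sigma$ takes its values in a translate of $\sigma^{-1}\ZZ$. Using the distance to this lattice as a test function, we see that $d_W(\bar K/\sigma,N)\geq c\min(1,1/\sigma)$. We do not know whether the factor $\Lambda(\sigma)$ can be removed. It enters only through Lemma \ref{lem:AKN}, which for constant $p_e=p$ is a bound on $\frac{d^2}{dp^2}\EE[K]$, the specific heat of percolation.
\end{remark}

\begin{remark}\rm
The theorem does not extend to arbitrary matroids. If $S$ is binomial with parameters $2n$ and $1/2$, then $\max(n-S,0)$ is the rank deficiency of a random subset of a uniform matroid. It satisfies the assumptions of Theorem \ref{thm:third} and has variance of order $n$, but its limit is not Gaussian. The statement also fails for site percolation on arbitrary graphs, as a large star shows.
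\end{remark}

The proof needs three lemmas. The first is a second-order version of the argument in \cite{AKN}. We state it for hypergraphs in view of Section \ref{sec:cubical}.

\begin{lemma}\label{lem:AKN}
For a finite hypergraph whose edges have at most $s$ vertices,
\begin{equation}\label{eq:AKN}
\sum_{e\neq f}p_eq_ep_fq_f\,\EE[\Delta_e\Delta_fK]\leq Cs\,W\Lambda(W)\,.
\end{equation}
For a graph, it follows that
\begin{equation}\label{eq:AKN2}
\EE\sum_{\{A,B\}}\Big(\sum_{e\in E(A,B)}p_e\Big)^2\leq CW\Lambda(W)\,.
\end{equation}
\end{lemma}
\begin{proof}
For $S\subset V$ let $E(S)$ be the set of edges that meet $S$, and put
$$
\tau(S):=\sum_{e\in E(S)}p_e\,,\qquad o(S):=\sum_{e\in E(S)}\omega_e\,,\qquad H(S):=o(S)-\tau(S)\,.
$$
Replace each $p_e$ by $p_e+\theta p_eq_e$. The left-hand side of \eqref{eq:AKN} is the second derivative of the resulting mean of $K$ at $\theta=0$. The event that $S$ is a cluster depends only on the edges in $E(S)$, so this mean equals
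$$
\sum_{S\subset V}\EE\Big[\1\{S\text{ is a cluster}\}\prod_{e\in E(S)}\big(1+\theta(\omega_e-p_e)\big)\Big]\,.
$$
Differentiating twice, we see that the left-hand side of \eqref{eq:AKN} is at most $\EE\sum_AH(A)^2$.

A cluster can be explored from a given starting set by querying, one at a time, the edges that meet the vertices found so far. The exploration of $A$ queries exactly the edges in $E(A)$.

Consider first the clusters with $\tau(A)\leq1$. For these, $H(A)^2\leq\tau(A)+o(A)^2$, and $\sum_A\tau(A)\leq sW$. If $C_e$ denotes the cluster containing the open edge $e$, then
$$
\EE\sum_Ao(A)^2\1\{\tau(A)\leq1\}=\sum_ep_e\,\EE\big[o(C_e)\1\{\tau(C_e)\leq1\}\,\big|\,\omega_e=1\big]\leq2W\,.
$$
Indeed, explore from $e$ and stop before the probabilities of the queried edges add up to more than $1$. This finds at most one further open edge in expectation.

Next, let $C_v$ be the cluster of the vertex $v$ and put $d(v):=\sum_{e\ni v}p_e$. Since $\sum_{v\in A}d(v)\geq\tau(A)$,
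$$
\sum_AH(A)^2\1\{\tau(A)>1\}\leq\sum_vd(v)Y_v\qquad\text{with}\qquad Y_v:=\frac{H(C_v)^2}{\tau(C_v)}\1\{\tau(C_v)>1\}\,.
$$
We may assume that $W>1$, and we put $J:=\lceil\log_2W\rceil$. Along the exploration from $v$, the variable $H(C_v)$ is the terminal value of a martingale with $\langle H\rangle\leq\tau(C_v)$. Applying \eqref{eq:Freedman} on each of the events $\{2^{i-1}<\tau(C_v)\leq2^i\}$, $1\leq i\leq J$, we get
$$
P(Y_v\geq x)\leq\min(1,2Je^{-x/8})+2\sum_{i\geq1}\exp\Big(-\tfrac34\sqrt{2^{i-1}x}\Big)\,,\qquad x>0\,.
$$
Integration gives $\EE[Y_v]\leq8\log(2J)+C\leq C\Lambda(W)$. As $\sum_vd(v)\leq sW$, this proves \eqref{eq:AKN}. By \eqref{eq:parallel}, the off-diagonal terms in \eqref{eq:AKN2} add up to the left-hand side of \eqref{eq:AKN}. The diagonal terms contribute at most $W$.
\end{proof}

Lemma \ref{lem:AKN} is useful only if $W$ is not much larger than $\sigma^2$. In general it can be larger by an arbitrary factor, and the remaining two lemmas deal with this.

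An edge $e$ can be replaced by $m$ parallel edges, each closed with probability $q_e^{1/m}$, without changing the law of $K$. \emph{For the rest of Section 3 we therefore assume that $G$ is a graph and that $p_e\leq1/2$ for all $e$.}

Put $w_e:=-\log q_e\in[p_e,2p_e]$ and place independent Poisson processes of rates $w_e$ on the edges. An edge is open at time $t$ if it has an arrival in $[0,t]$, so that time $1$ gives the original model. Let $K_t$ be the number of clusters at time $t$, and let $\cA_t$ be the $\sigma$-field generated by the arrivals up to time $t$. Write $w(\partial A)$ for the total rate of the edges leaving $A$. With sums running over the clusters at time $t$, define
$$
\lambda(t):=\frac12\,\EE\sum_Aw(\partial A)\,,\qquad Y_D(t):=\sum_Aw(\partial A)\1\{w(\partial A)\leq D\}\,,\qquad y_D:=\max_{t\leq1/4}\EE[Y_D(t)]\,.
$$
The function $\lambda$ is non-increasing and equals $-\frac d{dt}\EE[K_t]$.

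If all influences are at least $\eta$, Bessel's inequality gives $W\leq2\eta^{-2}\sigma^2$. The point of the next lemma is that for graphs the exponent can be taken strictly smaller than $2$.

\begin{lemma}\label{lem:key}
\begin{itemize}
\item[(a)] For every $D>0$ we have $\lambda(1/2)\leq4e^{-D/8}W+4y_D$.
\item[(b)] Let $0<\eta\leq1/2$. If $\EE[h_e]\geq\eta$ for all $e\in E$, then $W\leq64\,\eta^{-17/9}\sigma^2$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Put $\rho(t):=\EE[K_t-K_1]=\int_t^1\lambda(r)\,dr$. The difference $K_t-K_1$ is at most the number of clusters at time $t$ whose boundary receives an arrival in $(t,1]$. Hence, for $t\leq1/4$,
$$
\rho(t)\leq\EE\sum_A\min(1,w(\partial A))\leq\frac{2\lambda(t)}D+y_D\,.
$$
In other words, $\rho'\leq-\frac D2(\rho-y_D)$ on $[0,1/4]$. Since $\rho(0)\leq W$, we obtain $\rho(1/4)\leq e^{-D/8}W+y_D$. Monotonicity of $\lambda$ gives $\lambda(1/2)\leq4\rho(1/4)$, and (a) follows.

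(b) Let $v_t(e)$ be the conditional probability, given $\cA_t$, that $e$ joins two distinct clusters at time $1$. Apply the lower bound in \eqref{eq:Poisson} to the arrivals in $(t,1]$, conditionally on $\cA_t$. This yields $\Var(K_1\,|\,\cA_t)\geq(1-t)\sum_ew_ev_t(e)^2$, and thus
\begin{equation}\label{eq:Bessel}
\EE\sum_ew_ev_t(e)^2\leq2\sigma^2\,,\qquad t\leq1/2\,.
\end{equation}
Suppose that $e$ leaves a cluster $A$ at time $t$ with $w(\partial A)\leq D$. Then $v_t(e)\geq e^{-D}$, because with at least this probability the boundary of $A$ receives no further arrival. Each edge leaves at most two clusters, so \eqref{eq:Bessel} implies that $y_D\leq4e^{2D}\sigma^2$.

We have $\EE[v_{1/2}(e)]=q_e\EE[h_e]\geq\eta/2$, and $v_{1/2}(e)$ vanishes unless $e$ joins distinct clusters at time $1/2$. By the Cauchy-Schwarz inequality, \eqref{eq:Bessel} and (a),
$$
\frac{\eta^2W^2}4\leq\Big(\EE\sum_ew_ev_{1/2}(e)\Big)^2\leq2\sigma^2\lambda(1/2)\leq8\sigma^2e^{-D/8}W+32\,e^{2D}\sigma^4\,.
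$$
Therefore $W\leq64e^{-D/8}\eta^{-2}\sigma^2$ or $W\leq16e^D\eta^{-1}\sigma^2$. The choice $D=\frac89\log(1/\eta)$ proves (b).
\end{proof}

We now reveal the edges one by one, always choosing an edge of smallest conditional influence. Let $\cF_i$ be the $\sigma$-field generated by the first $i$ steps. The edge $e_i$ is an unrevealed edge that minimizes $\EE[h_e\,|\,\cF_{i-1}]$, with ties broken by a fixed order, and $u_i$ denotes the minimal value. Put
$$
M_i:=\EE[K\,|\,\cF_i]\,,\qquad\sigma_i^2:=\Var(K\,|\,\cF_i)\,,\qquad\xi_i:=M_i-M_{i-1}=-u_i(\omega_{e_i}-p_{e_i})\,.
$$
Let $G_i$ arise from $G$ by contracting the revealed open edges and deleting the revealed closed ones. Given $\cF_i$, the variable $K$ is the component count of $G_i$, so all our estimates apply conditionally.

\begin{lemma}\label{lem:cumulant}
With $Q(A,B):=\sum_ip_{e_i}u_i\1\{e_i\in E(A,B)\}$ we have $\kappa_3\leq3\,\EE\sum_{\{A,B\}}Q(A,B)^2$.
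\end{lemma}
\begin{proof}
Expanding $(\sum_i\xi_i)^3$ gives $\kappa_3=\sum_i\EE[\xi_i^3]+3\sum_i\EE[\xi_i\sigma_i^2]$, and $\EE[\xi_i^3]\leq0$ because $p_e\leq1/2$. Fix $i$ and write $e=e_i$. Since $K_e^+=K_e^--h_e$,
\begin{align*}
\EE[\xi_i\sigma_i^2\,|\,\cF_{i-1}]&=p_eq_eu_i\big(\Var(K_e^-\,|\,\cF_{i-1})-\Var(K_e^+\,|\,\cF_{i-1})\big)\leq2p_eq_eu_i\cov(K_e^-,h_e\,|\,\cF_{i-1})\\
&=2\,\EE\big[p_eu_i(1-\omega_e)\cov(K,h_e\,|\,\cF_i)\,\big|\,\cF_{i-1}\big]\,.
\end{align*}
For $j>i$ and $f=e_j$, the $j$th increment of the martingale $\EE[h_e\,|\,\cF_j]$ equals $-\EE[\Delta_e\Delta_fK\,|\,\cF_{j-1}](\omega_f-p_f)$. Moreover, given $\cF_{j-1}$, the variable $\Delta_e\Delta_fK$ is independent of $\omega_f$. Hence
$$
\cov(K,h_e\,|\,\cF_i)=\sum_{j>i}\EE\big[p_{e_j}u_j(1-\omega_{e_j})\,\Delta_e\Delta_{e_j}K\,\big|\,\cF_i\big]\,.
$$
Using \eqref{eq:parallel}, we arrive at
$$
\kappa_3\leq6\,\EE\sum_{\{A,B\}}\sum_{i<j}p_{e_i}u_i\,p_{e_j}u_j\,\1\{e_i,e_j\in E(A,B)\}\,,
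$$
which implies the claim.
\end{proof}

For $j\geq1$ let $T_j$ be the first time $i\geq0$ at which $\EE[h_e\,|\,\cF_i]>2^{-j}$ for all unrevealed edges $e$. This is a stopping time, bounded by $|E|$. Let $E_j$ be the set of edges that are still unrevealed at time $T_j$, and let $W_j:=\sum_{e\in E_j}p_e$. Lemma \ref{lem:key}(b), applied to $G_{T_j}$, gives
\begin{equation}\label{eq:Wj}
W_j\leq64\cdot2^{17j/9}\,\sigma_{T_j}^2\,,\qquad\text{where}\qquad\EE[\sigma_{T_j}^2]\leq\sigma^2\,.
\end{equation}
The choice of $e_i$ as a minimizer ensures that
\begin{equation}\label{eq:greedy}
u_i>2^{-j}\quad\Longrightarrow\quad e_i\in E_j\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:CLT}]
By \eqref{eq:greedy} we have $u_i\leq\sum_{j\geq1}2^{1-j}\1\{e_i\in E_j\}$. Therefore
$$
Q(A,B)\leq\sum_{j\geq1}2^{1-j}\sum_{e\in E_j\cap E(A,B)}p_e\,.
$$
We use Minkowski's inequality for the norm $(\EE\sum_{\{A,B\}}(\,\cdot\,)^2)^{1/2}$ and apply \eqref{eq:AKN2} to each $G_{T_j}$. With Lemma \ref{lem:cumulant} this yields
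\begin{equation}\label{eq:Minkowski}
\kappa_3\leq C\Big(\sum_{j\geq1}2^{-j}\big(\EE[W_j\Lambda(W_j)]\big)^{1/2}\Big)^2\,.
\end{equation}
Since $64\cdot4^jx^2+16\leq(x+16)^{j+4}$ for $x\geq0$, we deduce from \eqref{eq:Wj} that $\Lambda(W_j)\leq3j\Lambda(\sigma_{T_j})$. Put $a:=\EE|\bar K|^3/\sigma^2$. Concavity gives $\Lambda(x)\leq\Lambda(a)(1+x/a)$ for all $x\geq0$, and Jensen's inequality gives $\EE[\sigma_{T_j}^3]\leq\EE|\bar K|^3=a\sigma^2$. Consequently,
$$
\EE[W_j\Lambda(W_j)]\leq Cj\,2^{17j/9}\,\EE[\sigma_{T_j}^2\Lambda(\sigma_{T_j})]\leq Cj\,2^{17j/9}\sigma^2\Lambda(a)\,.
$$
The series $\sum_j\sqrt j\,2^{-j/18}$ converges, so \eqref{eq:Minkowski} shows that $\kappa_3\leq C\sigma^2\Lambda(a)$.

The second bound in Theorem \ref{thm:third} now reads $a\leq2\sigma+2+C\Lambda(a)$. As $C\Lambda(a)\leq a/2+C'$ for an absolute constant $C'$, it follows that $a\leq4\sigma+C$ and $\Lambda(a)\leq C\Lambda(\sigma)$. This proves the bound on $\kappa_3$, and the bound on $d_W$ follows from Theorem \ref{thm:third}.

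Finally, if $\sigma$ stays bounded along a subsequence, then the possible values of $\bar K/\sigma$ stay uniformly separated, and the limit cannot be Gaussian.
\end{proof}

\subsection{A universal local limit theorem}\label{sec:LLT}

\begin{theorem}\label{thm:LLT}
For every $\eps\in(0,1)$ there is a constant $C_\eps$ such that, for every finite graph and all edge probabilities with $\sigma\geq1$,
$$
\sup_{k\in\ZZ}\Big|P(K=k)-\frac1{\sqrt{2\pi}\,\sigma}\exp\Big(-\frac{(k-\EE[K])^2}{2\sigma^2}\Big)\Big|\leq\frac{C_\eps}{\sigma^{2-\eps}}\qquad\text{and}\qquad d_K(\bar K/\sigma,N)\leq\frac{C_\eps}{\sigma^{1-\eps}}\,.
$$
\end{theorem}

Let $\varphi(t):=\EE[e^{\ii t\bar K}]$. Theorem \ref{thm:CLT} implies that
\begin{equation}\label{eq:smallt}
|\varphi(t)-e^{-\sigma^2t^2/2}|\leq C|t|\Lambda(\sigma)\,,\qquad t\in\RR\,,
\end{equation}
and this is trivially true if $\sigma=0$. It remains to bound $\varphi(t)$ for $|t|$ much larger than $1/\sigma$. We first do this when $W$ is of the order of the variance.

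\begin{lemma}\label{lem:regular}
For every $a\geq1$ there are constants $c,C>0$, depending only on $a$, such that $0<W\leq a\sigma^2$ implies
$$
|\varphi(t)|\leq e^{-c\sigma^2t^2}+C\sigma^{-2}\,,\qquad|t|\leq\pi\,.
$$
\end{lemma}
\begin{proof}
Choose $D$ with $8ae^{-D/8}=1$. By \eqref{eq:Poisson} and Lemma \ref{lem:key}(a),
$$
\sigma^2\leq\lambda(1)\leq\lambda(1/2)\leq\sigma^2/2+4y_D\,.
$$
Hence $Y:=Y_D(t_0)$ has mean at least $\sigma^2/8$ for some $t_0\leq1/4$. An additional arrival merges at most two clusters and leaves the boundaries of all others unchanged, so it changes $Y$ by at most $2D$. By \eqref{eq:Poisson} we have $\Var(Y)\leq C\sigma^2$, and therefore $P(Y<\sigma^2/16)\leq C\sigma^{-2}$.

Condition on $\cA_{t_0}$ and assume that $Y\geq\sigma^2/16$. There is a family $I$ of clusters $A$ with $w(\partial A)\leq D$ such that the edges between members of $I$ and non-members have total rate at least $Y/4$. Indeed, this holds on average if each eligible cluster is included independently with probability $1/2$. For $A\in I$ let $N_A$ be the number of arrivals in $(t_0,1]$ on edges between $A$ and non-members. These are independent Poisson variables. Their means $m_A$ satisfy $m_A\leq D$ and $\sum_{A\in I}m_A\geq3Y/16$.

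Call $A\in I$ a leaf if $N_A\leq1$ and no edge from $A$ to another member of $I$ has an arrival in $(t_0,1]$. This has probability at least $e^{-D}$. Thus the sum $Z$ of $m_A$ over all leaves has mean at least $c\sigma^2$. An additional arrival changes $Z$ by at most $2D$. As before, and after halving $c$, we get $P(Z<c\sigma^2\,|\,\cA_{t_0})\leq C\sigma^{-2}$.

Now condition also on the set of leaves and on all arrivals except those counted by the variables $N_A$ of the leaves. These $N_A$ are then independent Bernoulli variables with parameters $\pi_A=m_A/(1+m_A)$. A leaf with $N_A=1$ is attached to the rest of the graph by a single edge, so $K_1$ equals a constant minus the sum of these variables. For $|t|\leq\pi$ the conditional characteristic function therefore has modulus at most
$$
\prod_{A\text{ leaf}}\big(1-2\pi_A(1-\pi_A)(1-\cos t)\big)^{1/2}\leq e^{-cZt^2}\,.
$$
Taking expectations completes the proof.
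\end{proof}

\begin{lemma}\label{lem:decay}
For every $m\geq2$ there is a constant $C_m$ such that, for every graph with $\sigma>0$,
$$
|\varphi(t)|\leq C_m\big((\sigma|t|)^{-m}+\sigma^{-2}\big)\,,\qquad0<|t|\leq\pi\,.
$$
\end{lemma}
\begin{proof}
Run the exposure of Section \ref{sec:CLT}. Let $T$ be the minimum of $T_j$ and of the first time $i$ with $\sigma_i^2<\sigma^2/2$. We claim that there are $j$ and $x_0\geq5$, depending only on $m$, such that
\begin{equation}\label{eq:drop}
P(\sigma_T^2<\sigma^2/2)\leq2^{-m-1}\qquad\text{whenever }\sigma\geq x_0\,.
\end{equation}
For $i\leq T_j$ we have $u_i\leq2^{-j}$. Sorting these steps by the dyadic size of $u_i$ and using \eqref{eq:greedy} and \eqref{eq:Wj}, we find that
$$
\EE[(M_T-M_0)^2]\leq\EE\sum_{i\leq T_j}p_{e_i}u_i^2\leq\sum_{l>j}4^{1-l}\,\EE[W_l]\leq C2^{-j/9}\sigma^2\,.
$$
Put $Z:=\sigma_T^2/\sigma^2$, so that $\EE[Z]\leq1$. Apply \eqref{eq:smallt} at the point $1/\sigma$, once to $G$ and once, conditionally, to $G_T$. Since $\EE[\Lambda(\sigma_T)]\leq\Lambda(\sigma)$ by Jensen's inequality,
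$$
\EE[e^{-Z/2}]-e^{-1/2}\leq C\Lambda(\sigma)/\sigma+\EE|M_T-M_0|/\sigma\leq C\Lambda(\sigma)/\sigma+C2^{-j/18}\,.
$$
The function $\psi(z):=e^{-z/2}-e^{-1/2}+\frac12e^{-1/2}(z-1)$ is non-negative, and it is at least $\psi(1/2)>0$ on $[0,1/2]$. As $\EE[\psi(Z)]\leq\EE[e^{-Z/2}]-e^{-1/2}$, the claim \eqref{eq:drop} follows.

Let $\sigma\geq x_0$. On the event $\{\sigma_T^2\geq\sigma^2/2\}$ we have $T=T_j$, and by \eqref{eq:Wj} Lemma \ref{lem:regular} applies to $G_T$ with $a=64\cdot4^j$. On the complementary event, $\sigma_T\geq\sigma_{T-1}-1\geq\sigma/\sqrt2-1\geq\sigma/2$, because fixing one edge changes $K$ by at most one.

Fix $t$. Let $\Phi(x)$ be the supremum of $|\varphi(t)|$ over all graphs with $\sigma\geq x$, and put $b(x):=(x|t|)^{-m}+x^{-2}$. Conditioning on $\cF_T$, we have shown that
$$
\Phi(x)\leq B\,b(x)+2^{-m-1}\Phi(x/2)\,,\qquad x\geq x_0\,,
$$
where $B$ depends only on $m$. For $x<x_0$ we have $\Phi(x)\leq1\leq x_0^2\,b(x)$. Since $b(x/2)\leq2^mb(x)$, induction over dyadic ranges of $x$ gives $\Phi\leq\max(2B,x_0^2)\,b$.
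\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LLT}]
Put $t_1:=\sigma^{\eps/3-1}$ and $r(t):=|\varphi(t)-e^{-\sigma^2t^2/2}|$. For $|t|\leq t_1$ we use \eqref{eq:smallt}. For $t_1<|t|\leq\pi$, Lemma \ref{lem:decay} with $m=6/\eps$ gives $r(t)\leq C_\eps\sigma^{-2}$. By Fourier inversion, the first quantity in the theorem is at most
$$
\int_{-\pi}^\pi r(t)\,dt+\int_{|t|>\pi}e^{-\sigma^2t^2/2}\,dt\leq Ct_1^2\Lambda(\sigma)+C_\eps\sigma^{-2}\,.
$$
By Esseen's smoothing inequality \cite[Section XVI.3]{Feller}, the second one is at most
$$
C\int_{-1}^1\frac{r(t)}{|t|}\,dt+\frac C\sigma\leq Ct_1\Lambda(\sigma)+C_\eps\frac{\log\sigma}{\sigma^2}+\frac C\sigma\,.
$$
Both bounds are of the asserted order.
\end{proof}

\section{Applications to random graphs and random cubical complexes}\label{sec:appl}

\subsection{Inhomogeneous random graphs and percolation}

Theorems \ref{thm:CLT} and \ref{thm:LLT} require only a lower bound on the variance. The following one can be read off from the edge probabilities.

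\begin{lemma}\label{lem:variance}
Let $G$ be a simple graph and let $\pi_v:=\prod_{e\ni v}q_e$ be the probability that $v$ is isolated. Then
$$
\sigma^2\geq\frac S2\,,\qquad\text{where}\qquad S:=\sum_{v\in V}\pi_v(1-\pi_v)\,.
$$
\end{lemma}
\begin{proof}
Let $I$ be the number of isolated vertices. If $v$ is not isolated, closing all edges at $v$ increases $K$ by at least one. Hence $\EE[K\,|\,v\text{ is isolated}]-\EE[K]\geq1-\pi_v$, and so $\cov(K,I)\geq S$.

The isolation indicators of the endpoints of an edge $e=\{u,v\}$ have covariance $\pi_u\pi_vp_e/q_e\leq\frac12(\pi_u^2+\pi_v^2)p_e/q_e$, and those of non-adjacent vertices are independent. Moreover, $\pi_v\sum_{e\ni v}p_e/q_e$ is the probability that $v$ has exactly one open edge, which is at most $1-\pi_v$. It follows that $\Var(I)\leq2S$. The Cauchy-Schwarz inequality gives the claim.
\end{proof}

Thus the central and the local limit theorem hold for every sequence of inhomogeneous random graphs with $S\to\infty$. For the Erd\H{o}s-R\'enyi graph $\mathcal G(n,p)$ this condition is met whenever $n^2p\to\infty$ and $np-\log n\to-\infty$. A single bound therefore covers the range from the first edges to the connectivity threshold, including the critical window.

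\begin{corollary}\label{cor:perc}
Consider bond percolation with parameter $p\in[\delta,1-\delta]$ on a simple graph with $n$ vertices, all of degree between $1$ and $D$. Then
$$
d_W(\bar K/\sigma,N)\leq C\,\frac{\Lambda(n)}{\sqrt n}\,,
$$
where $C$ depends only on $\delta$ and $D$. For large $n$, the two errors in Theorem \ref{thm:LLT} are $O(n^{-1+\eps})$ and $O(n^{-1/2+\eps})$, respectively.
\end{corollary}
\begin{proof}
Lemma \ref{lem:variance} and the Poincar\'e inequality give $\frac12p(1-p)^Dn\leq\sigma^2\leq Dn$. Now apply Theorems \ref{thm:CLT} and \ref{thm:LLT}.
\end{proof}

The corollary includes boxes and tori of $\ZZ^d$ at the critical point, for every $d$. It also includes graphs without any symmetry or amenability, such as expanders.

\subsection{Betti numbers of random cubical complexes}\label{sec:cubical}

Fix $d\geq2$ and $n\geq3$, and divide the torus $\TT:=(\RR/n\ZZ)^d$ into $n^d$ closed unit cubes. Keep each cube independently with probability $p\in(0,1)$ and let $\cC$ be the union of the kept cubes. This is the voxel model of Werman and Wright \cite{WW}. Its intrinsic volumes are
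$$
V_j(\cC)=\sum_D(-1)^{\dim D-j}\binom{\dim D}{j}\1\{D\subset\cC\}\,,\qquad j=0,\ldots,d\,,
$$
where $D$ runs over the relatively open faces of the cubes. In particular, $V_0(\cC)$ is the Euler characteristic. Let $\beta_j(\cC)$ denote the Betti numbers over a fixed field.

Let $\bB$ be the vector formed by $V_0(\cC),\ldots,V_d(\cC)$, $\beta_0(\cC)$, $\beta_{d-1}(\cC)$ and, if $d=3$, also $\beta_1(\cC)$. For $d\leq3$ it contains all Betti numbers except $\beta_d(\cC)\in\{0,1\}$.

\begin{theorem}\label{thm:Betti}
Put $\widetilde\bB:=n^{-d/2}(\bB-\EE[\bB])$ and let $\bN$ be a centred Gaussian vector with the same covariance matrix. There is a constant $C$, depending only on $d$, such that for all $n\geq3$ and all $p\in(0,1)$,
$$
d_3(\widetilde\bB,\bN)\leq C\,\frac{\Lambda(n)}{n^{d/2}}\,.
$$
\end{theorem}
\begin{proof}
In this proof, constants may depend on $d$. Call $F$ admissible if $|\Delta_kF|\leq C$ for all $k$ and $\Theta(F)\leq Cn^d\Lambda(n)$. Sums and differences of boundedly many admissible functionals are admissible. Call $F$ local if it is a sum over the faces $D$ of bounded terms, each depending only on the cubes that contain $D$. Local functionals are admissible, and the intrinsic volumes are local.

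Consider the hypergraph on the lattice points of $\TT$ whose edges are the corner sets of the cubes, an edge being open if its cube is kept. Its component count $K$ is supermodular, so it is admissible by Lemma \ref{lem:AKN}. Two cubes intersect exactly when they share a corner. Hence $\beta_0(\cC)=K-U$, where $U$ is the number of lattice points outside $\cC$. Since $U$ is local, $\beta_0(\cC)$ is admissible.

Next, consider the hypergraph on the $(d-1)$-dimensional faces whose edges are the sets of facets of the cubes, an edge now being open if its cube is removed. Its component count $K'$ is admissible for the same reason. The components of $\TT\setminus\cC$ correspond to the classes of removed cubes that are connected through facets. Thus $\beta_0(\TT\setminus\cC)=K'-U'$, where the local functional $U'$ counts the facets that belong to no removed cube. By Poincar\'e-Lefschetz duality, $H_d(\TT,\cC)$ has dimension $\beta_0(\TT\setminus\cC)$. The exact sequence
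$$
H_d(\TT)\to H_d(\TT,\cC)\to H_{d-1}(\cC)\to H_{d-1}(\TT)
$$
then shows that $|\beta_{d-1}(\cC)-(K'-U')|\leq d$. For $d=3$ we use in addition that $\beta_1=\beta_0+\beta_2-\beta_3-V_0$.

It follows that $\bB$ is within distance $C$ of a vector $\bB'$ with admissible entries. Theorem \ref{thm:multi} with $b=Cn^{-d/2}$ gives the asserted bound for $n^{-d/2}(\bB'-\EE[\bB'])$. Passing from $\bB'$ to $\bB$ moves the normalized vector by $O(n^{-d/2})$. The normalized variances are bounded by the Poincar\'e inequality, so the covariances also change by $O(n^{-d/2})$. Finally, the interpolation in the proof of Theorem \ref{thm:multi} shows that two centred Gaussian vectors with covariance matrices $\Sigma$ and $\Sigma'$ are at $d_3$-distance at most $\frac12\sum_{i,j}|\Sigma_{ij}-\Sigma_{ij}'|$.
\end{proof}

\begin{remark}\rm
For fixed $p$, the Betti numbers in $\bB$ have variance of order $n^d$, so the normalization is the right one. To see the lower bound, pack disjoint blocks of side length $5$ into $\TT$. Call a block active if its non-central cubes are all removed (for $\beta_0$), all kept (for $K'-U'$), or all removed except the eight horizontal neighbours of the centre (for $\beta_1$ when $d=3$). Given all cubes other than the centres of the active blocks, the functional is a constant plus or minus a binomial variable, with one trial per active block.
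\end{remark}

\begin{remark}\rm
The Betti numbers $\beta_j$ with $1\leq j\leq d-2$ in dimensions $d\geq4$ are not covered. They do not reduce to component counts in this way, and we have no substitute for Lemma \ref{lem:AKN} in that case.
\end{remark}

\end{document}
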